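# An exact formula for the Sine$_\beta$ process

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\beta>0$ we compute the law of the $\mathrm{Sine}_\beta$ process in a bounded interval as an explicit convergent series. The gap probability, and the whole distribution of the number of points, become sums over pairs of partitions whose terms are products of Gamma functions, sines and linear factors. We also prove that the law in every bounded interval extends holomorphically to the half-plane $\operatorname{Re}\beta>0$. In particular, gap probabilities have no phase transition at $\beta=2$ or at any other $\beta$. This answers a question of Deift recorded by Valkó and Virág.

## 1. Introduction

The $\mathrm{Sine}_\beta$ process is the bulk limit of $\beta$-ensembles, normalized to have intensity $1/2\pi$. Valkó and Virág [VV] constructed it from the Brownian carousel, and Killip and Stoiciu [KS] from the circular ensemble. The two constructions agree [Na].

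Two basic questions remained. Can its statistics be computed explicitly for general $\beta$, as they can for $\beta=1,2,4$? And do they depend analytically on $\beta$? Valkó and Virág showed that the diffusion defining the process has a phase transition at $\beta=2$. They recorded Deift's question whether this transition appears in the gap probabilities.

### Previous results

* For $\beta=1,2,4$ there are the determinantal and Pfaffian formulas of Gaudin, Mehta and Dyson [Me]. For $\beta=2$, Gamayun, Iorgov and Lisovyy [GIL] expanded the gap probability in conformal blocks of central charge $1$.
* For even $\beta$, Forrester expressed the correlation functions through Jack hypergeometric functions [Fo, Ch. 13]. For rational $\beta$, Ha [Ha] and Okounkov [Ok] gave multiple integrals whose dimension depends on the numerator and denominator of $\beta$.
* For general $\beta$, Qu and Valkó [QV] represented the pair correlation as an expectation for a diffusion. Assiotis and Najnudel [AN] represented all correlation functions as expectations for a random entire function and found their leading behaviour at short distance. Fang [Fa] found the first corrections.
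* Li, Qu, Valkó and Virág [LQVV] proved that the pair correlation is holomorphic in $\operatorname{Re}\beta>0$. Assiotis [As] showed that its leading large-distance asymptotics change at $\beta=2$.

To my knowledge, no explicit evaluation of the gap probability was known for any irrational $\beta$. Analyticity was also open, both for gap probabilities and for correlations of order three or more.

### Results

Fix $I=[0,t]$. The law of a point process $\Xi$ in $I$ is described by its Janossy densities $J_k$. These are the symmetric functions such that

$$\mathbb E f(\Xi\cap I)=f(\emptyset)+\sum_{k\ge1}\frac1{k!}\int_{I^k}\big(f(x)-f(\emptyset)\big)J_k(x)\,dx. \tag{1}$$

Let $\mathcal X$ be the Banach space of sequences $(f_k)_{k\ge1}$ of continuous symmetric functions on $I^k$, with norm $\sum_k\sup|f_k|$.

**Theorem 1 (no phase transition).** *The sequence $J=(J_k)$ of Janossy densities of $\mathrm{Sine}_\beta$ extends to a holomorphic $\mathcal X$-valued function on $\operatorname{Re}\beta>0$. Consequently, all gap probabilities and all correlation functions extend holomorphically to this half-plane. So does $\mathbb E f(\mathrm{Sine}_\beta\cap I)$ for every measurable $f$ that grows at most exponentially in the number of points.*

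To state the formula, put

$$\gamma=\beta/2,\quad \varepsilon=1-\gamma,\quad q=e^{\mathrm i\pi\gamma},\quad g_k=\Gamma(1+\gamma k),\quad V(x)=\prod_{i<j}|x_i-x_j|,$$

$$[k]=\frac{\sin\pi\gamma k}{\sin\pi\gamma},\quad [k]_a=[k][k+1]\cdots[k+a-1],\quad [a]!=[1]_a,\quad W_n(a,b)=\frac{[n]_a[n]_b}{[2n]_{a+b}}.$$

For a partition $\kappa$ with conjugate $\kappa'$, define the following products over the cells $(i,j)\in\kappa$:

$$(u)_\kappa=\prod\big(u+j-1-\gamma(i-1)\big),$$

$$h_\kappa=\prod\big(\kappa_i-j+\gamma(\kappa'_j-i)+\gamma\big),\qquad h'_\kappa=\prod\big(\kappa_i-j+\gamma(\kappa'_j-i)+1\big).$$

Let $P_\kappa$ be the monic Jack symmetric function with parameter $1/\gamma$. We write $P_\kappa[cx]$ for its value when each power sum $p_k$ is replaced by $c\sum_jx_j^k$. For $x\in I^n$ set

$$F_n(x)=e^{-\mathrm i\gamma\sum x_j}\sum_\kappa\frac{(-n\gamma)_\kappa}{(-2n\gamma)_\kappa}\,\frac{(-\mathrm i\gamma)^{|\kappa|}P_\kappa[-2x]}{h'_\kappa},$$

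$$R_n=A_nV^{2\gamma}F_n,\qquad A_n=\gamma^{\gamma n(n-1)}\Big(\frac{g_1}{2\pi}\Big)^n\prod_{k=0}^{n-1}\frac{g_k}{g_{n+k}}.$$

Write $R_n=\sum_dR_{n,d}$, where $R_{n,d}$ comes from the homogeneous part of $F_n$ of degree $d$.

For tuples $x,y$ let $\sigma(x,y)=\sum_{i,j}\operatorname{sgn}(y_j-x_i)$. For symmetric $f$ define

$$\mathcal I_{a,b}f(x)=\frac1{a!\,b!}\int_{I^a}\int_{I^b}q^{\sigma(y,x)+\sigma(x,z)+\sigma(y,z)}f(x,y,z)\,dz\,dy .$$

Finally, let $\mathcal D$ be the set of $\gamma>0$ with $\inf_{k\ge1}\operatorname{dist}(k\gamma,\mathbb Z)^{1/k}>0$. It contains every positive irrational number that is not a Liouville number.

**Theorem 2 (the law of $\mathrm{Sine}_\beta$).** *For all $t>0$ and $k\ge1$,*

$$\boxed{\;J_k=\sum_{n\ge k}(-1)^{n-k}\sum_{a+b=n-k}W_{1-n}(a,b)\;\mathcal I_{a,b}R_n.\;}\tag{2}$$

*More precisely, let $T_{n,d}\in\mathcal X$ be the contribution of $R_{n,d}$ to the right side. It is meromorphic in $\operatorname{Re}\gamma>0$, with poles only at rational points, and the following hold.*

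1. *If $\gamma\in\mathcal D$, or if $\gamma$ is non-real with $\operatorname{Re}\gamma>0$, then $\sum_{n,d}T_{n,d}$ converges absolutely in $\mathcal X$ to $J$.*
2. *If $\gamma>0$ is rational, the same is true with each $T_{n,d}$ replaced by the constant term of its Laurent expansion at $\gamma$.*
3. *If $\gamma>0$ is any irrational number, then $\sum_{2n+d<r}T_{n,d}\to J$ as $r\to\infty$ through the denominators of reduced fractions with $|\gamma-p/r|<1/(2r^2)$.*

For the number $\mathcal N_t$ of points in $[0,t]$, all the integrals can be evaluated. Put $\Delta_n=n+\gamma n(n-1)$ and

$$K_n=\frac{\gamma^{\gamma n(n-1)}}{n!\,(2\pi)^n}\prod_{j=0}^{n-1}\frac{g_j^3\,g_{j+1}}{g_{n+j}\,\Gamma(2+\gamma(n+j-1))},$$

$$v_{n,k}=(-1)^{n-k}\sum_{a+b=n-k}\frac{[n]!\;W_{1-n}(a,b)}{[a]!\,[b]!\,[k]!}\quad(1\le k\le n),\qquad v_{n,0}=-\sum_{k=1}^nv_{n,k}.$$

For partitions $\lambda,\mu$ let

$$E_{\lambda\mu}(u)=\prod_{(i,j)\in\lambda}\big(u+\lambda_i-j+\gamma(\mu'_j-i)+1\big)\big(u+\lambda_i-j+\gamma(\mu'_j-i)+\gamma\big),$$

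$$D_{\lambda\mu}(u)=E_{\lambda\lambda}(0)E_{\mu\mu}(0)E_{\lambda\mu}(u)E_{\mu\lambda}(-u).$$

Set $B_1=1$. For $n\ge2$, summing over $\lambda$ with at most $n$ rows and over all $\mu$, set

$$B_n(t)=\sum_{\lambda,\mu}(-\mathrm i\gamma t)^{|\lambda|+|\mu|}\,\frac{(n\gamma)_\lambda\,(n\gamma+\varepsilon)_\lambda^2\;(-n\gamma)_\mu^2\,(-n\gamma-\varepsilon)_\mu}{D_{\lambda\mu}(2n\gamma+\varepsilon)} .$$

**Theorem 3 (gap and counting probabilities).** *For all $\beta>0$, $t>0$ and $k\ge0$,*

$$\boxed{\;\mathbb P(\mathcal N_t=k)=\mathbf 1_{k=0}+\sum_{n\ge\max(k,1)}v_{n,k}\,K_n\,t^{\Delta_n}B_n(t).\;}\tag{3}$$

*The series in the monomials $t^{\Delta_n+d}$ is understood as in Theorem 2. In cases 1 and 2 it may be differentiated in $t$ term by term.*

For example, the gap probability begins

$$\mathbb P(\mathcal N_t=0)=1-\frac t{2\pi}+K_2\,t^{2+\beta}B_2(t)-\frac{K_3}{\cos\pi\beta}\,t^{3+3\beta}B_3(t)+\cdots. \tag{4}$$

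Its second derivative, multiplied by $2\pi$, is the level spacing density. At rational $\beta$ the poles cancel between terms and can leave powers of $\log t$. The $B_n$ are confluent Virasoro conformal blocks of central charge $1-6(1-\gamma)^2/\gamma$, so (3) extends the expansion of [GIL] from $\beta=2$ to all $\beta$.

**Method.** We continue the $N$-particle circular ensemble to slightly negative $\operatorname{Re}\beta$. There the interaction decays at imaginary infinity, so particles can be moved off the circle by Cauchy's theorem. One combination of Janossy densities then collapses to a single Selberg integral (§4). We invert this relation (§5) and let $N\to\infty$, using the maximum principle to pass the poles at rational $\beta$ (§6).

The contour technique goes back to Dotsenko and Fateev [DF], and the Jack expansion of Selberg integrals to Kaneko [Kan] and Forrester. Only Theorem 3 uses conformal blocks.

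## 2. Tools

We use the following identities [Ma, VI.10]:

$$\sum_\kappa\frac{h_\kappa}{h'_\kappa}P_\kappa(X)P_\kappa(Y)=\exp\Big(\gamma\sum_{k\ge1}\frac{p_k(X)p_k(Y)}k\Big),\tag{5}$$

$$P_\kappa\big|_{p_1=p_2=\dots=c}=\frac{(c\gamma)_\kappa}{h_\kappa},\qquad\sum_\kappa\frac{P_\kappa}{h'_\kappa}=e^{p_1}.\tag{6}$$

By [KnS], the monomial coefficients of $h_\kappa P_\kappa$ are polynomials in $\gamma$ of degree at most $|\kappa|$.

We also need a special case of the integrals of Selberg and Kadell [Kad, FW]. Let $1\le n<N$ and $M=N-n$. Let $\gamma\notin\mathbb Q$ with $-1/N<\operatorname{Re}\gamma<0$, and put

$$\varrho(u)=V(u)^{2\gamma}\prod_{l=1}^M\big(u_l(1-u_l)\big)^{\nu},\qquad \nu=-\gamma(N-1)-1.$$

Selberg's convergence conditions hold, since $\operatorname{Re}(\nu+1)>0$, $\operatorname{Re}\gamma>-1/M$ and $\operatorname{Re}(\nu+1+(M-1)\gamma)=-n\operatorname{Re}\gamma>0$. Integrating over $[0,1]^M$ and writing $\langle f\rangle_\varrho=\int f\varrho/\int\varrho$, the two formulas read

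$$\int\varrho=\frac{\prod_{k=n}^{N-1}\Gamma(-\gamma k)^2}{\prod_{k=2n}^{N+n-1}\Gamma(-\gamma k)}\prod_{k=1}^M\frac{g_k}{g_1},\qquad \langle P_\kappa\rangle_\varrho=\frac{(M\gamma)_\kappa(-n\gamma)_\kappa}{h_\kappa\,(-2n\gamma)_\kappa}.\tag{7}$$

Combining this with (5) and summing by degree gives, for $\max_j|w_j|<1$,

$$\Big\langle\prod_{j,l}(1-w_ju_l)^{2\gamma}\Big\rangle_\varrho=\sum_\kappa\tau^N_\kappa(w),\qquad \tau^N_\kappa(w):=\frac{(M\gamma)_\kappa(-n\gamma)_\kappa}{(-2n\gamma)_\kappa}\frac{P_\kappa[-2w]}{h'_\kappa}.\tag{8}$$

We use this definition of $\tau_\kappa^N$ for all $\gamma\notin\mathbb Q$ and $1\le n\le N$.

**Small divisors.** For complex $\gamma$ put

$$\delta_k=\min\big(1,\operatorname{dist}(k\gamma,\mathbb Z)\big),\qquad\omega_m=\delta_1\cdots\delta_m.$$

Note that $|\sin\pi k\gamma|\ge2\delta_k$. From now on $c$ and $C$ denote positive constants that depend only on $t$ and on the set in which $\gamma$ ranges.

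If $\gamma\in\mathcal D$, then $\omega_m\ge c^m$. To see this, follow Hardy and Littlewood [HL] and take $Q=q^2$ in Euler's formal identity

$$\sum_{m\ge0}\frac{z^m}{(1-Q)\cdots(1-Q^m)}=\exp\sum_{k\ge1}\frac{z^k}{k(1-Q^k)}.$$

Since $4\delta_k\le|1-Q^k|\le2\pi\delta_k$, the right side has a positive radius of convergence. Hence so does the left side, which is the claim.

A *sector* is a set

$$\Omega=\{\gamma:\ |\gamma|<L,\ |\operatorname{Re}\gamma-\gamma_0|<L|\operatorname{Im}\gamma|\},\qquad\gamma_0\in\mathcal D,\quad L>1+\gamma_0.$$

It has two convex components, containing $\mathrm i$ and $-\mathrm i$. Its closure avoids $(-\infty,0]$. For $\gamma\in\Omega$ and real $r$ we have $|\gamma-r|\ge c|\gamma_0-r|$. Therefore

$$\omega_m\ge c^m\quad\text{uniformly on }\Omega.\tag{9}$$

## 3. A bound for the Jack series

**Lemma 4.** *Let $\gamma\notin\mathbb Q$ range in a compact subset of $\mathbb C\setminus(-\infty,0]$. For $1\le n\le N$, $\max_j|w_j|\le t/N$ and $|\kappa|=d$,*

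$$|\tau_\kappa^N(w)|\le C^{n^2+d}\,\frac{\omega_{2n-1}}{\omega_{2n+d}}\prod_{s=1}^d\Big(\frac1{\sqrt s}+\frac1N\Big).$$

*Proof.* Let $H_\kappa$ be the ordinary hook product, and put $r=t/N$. We bound three factors separately.

*The Jack function.* First take $\gamma\in[1,2]$. Apply (5) to the specialization $p_k=-2\sum_j w_j^k$ and its complex conjugate. All terms are nonnegative and $\gamma|p_k|^2\le8n^2r^{2k}$, so

$$\frac{h_\kappa}{h'_\kappa}\big|P_\kappa[-2w]\big|^2\le\binom{8n^2+d-1}{d}r^{2d}\le2^{8n^2+d}r^{2d}.$$

Thus $|h_\kappa P_\kappa[-2w]|\le C^{n^2+d}r^dH_\kappa$ on $[1,2]$. The function $h_\kappa P_\kappa[-2w]$ is a polynomial in $\gamma$ of degree at most $d$. By Bernstein's growth inequality, the bound extends to any bounded set of complex $\gamma$ with a larger $C$.

On our compact set, $|u+\gamma v|\ge c(u+v)$ for $u,v\ge0$. So $|h_\kappa|$ and $|h'_\kappa|$ are at least $c^dH_\kappa$, and

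$$\big|P_\kappa[-2w]/h'_\kappa\big|\le C^{n^2+d}N^{-d}/H_\kappa .$$

*The factor $(M\gamma)_\kappa$.* We have $\prod_{(i,j)\in\kappa}\max(i,j)\le4^dH_\kappa$. Indeed, consider the cells of row $i$ with $j\ge i$, if there are any. The product of their column indices, divided by the product of their hooks, is at most $\binom{\kappa_i}{i-1}\le2^{\kappa_i}$. The cells with $i>j$ are treated column by column in the same way. Hence

$$\frac{|(M\gamma)_\kappa|}{N^dH_\kappa}\le C^d\prod_{(i,j)\in\kappa}\Big(\frac1{\max(i,j)}+\frac1N\Big)\le C^d\prod_{s=1}^d\Big(\frac1{\sqrt s}+\frac1N\Big).$$

The last step holds because the $s$-th smallest value of $\max(i,j)$ is at least $\sqrt s$.

*The ratio $(-n\gamma)_\kappa/(-2n\gamma)_\kappa$.* Let row $i$ have length $L$, and put $k=2n+i-1$. This row contributes

$$\prod_{j=0}^{L-1}\Big|1+\frac{n\gamma}{j-k\gamma}\Big|.$$

If $L\le n|\gamma|$, each factor is at most $2$. Otherwise, arrange the numbers $|j-k\gamma|$ in increasing order. They are at least $\delta_k,\frac12,\frac22,\frac32,\dots$ respectively, so the product is at most

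$$\frac{1+L}{\delta_k}\prod_{s=1}^{L-1}\Big(1+\frac{2L}s\Big)\le\frac{16^L}{\delta_k}.$$

Different rows have different $k\in[2n,2n+d)$. So the whole ratio is at most $16^d\omega_{2n-1}/\omega_{2n+d}$ in absolute value. Multiplying the three bounds proves the lemma. ∎

There are at most $2^d$ partitions of $d$. By (9), each sector therefore has an $N_0>t$ with the following property: for all $N\ge N_0$, the series $\sum_\kappa\tau^N_\kappa$ is dominated on the sector by $C^{n^2}$ times one fixed convergent series.

## 4. An exact identity for $N$ particles

On $\mathbb T^N$, where $\mathbb T=(-\pi,\pi)$, put

$$\mathsf p_N(\theta)=\frac{N!\,g_1^N}{(2\pi)^Ng_N}\prod_{i<j}\Big|2\sin\frac{\theta_i-\theta_j}2\Big|^{2\gamma}.$$

For $\gamma>0$ this is $N!$ times the density of the circular $\beta$-ensemble. The Janossy densities of $\{N\theta_j\}$ in $I$ are

$$J^N_k(x)=\frac{N^{-k}}{(N-k)!}\int_{(\mathbb T\setminus N^{-1}I)^{N-k}}\mathsf p_N(x/N,\theta)\,d\theta,$$

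with $J_k^N=0$ for $k>N$. We use the same definition for complex $\gamma$.

For $1\le n\le N$, with $M=N-n$ and $w_j=1-e^{\mathrm ix_j/N}$, define

$$R^N_n(x)=A^N_n\prod_{i<j}\Big|2N\sin\frac{x_i-x_j}{2N}\Big|^{2\gamma}\,e^{-\mathrm i\gamma\frac MN\sum x_j}\sum_\kappa\tau_\kappa^N(w),$$

$$A_n^N=A_n\,\frac{N!}{M!\,N^n}\prod_{k=1}^{n-1}\frac{g_{N+k}}{(\gamma N)^{2\gamma k}\,g_{N-k}}.$$

We need one property of the operators $\mathcal I_{a,b}$. Sum $q^{\sigma(y,y')}$ over all ways of splitting $a+a'$ distinct reals into an $a$-set $y$ and an $a'$-set $y'$. The result is $[a+a']!/([a]![a']!)$, by the inversion-counting description of Gaussian binomial coefficients. Symmetrizing the integrand therefore gives

$$\mathcal I_{a,b}\,\mathcal I_{a',b'}=\frac{[a+a']!\,[b+b']!}{[a]![a']![b]![b']!}\;\mathcal I_{a+a',b+b'}.\tag{10}$$

**Proposition 5.** *Let $\Omega$ be a sector and $N\ge N_0$. For $\gamma\in\Omega$ with $\operatorname{Re}\gamma>0$, and for $1\le n\le N$,*

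$$\sum_{a,b\ge0}W_n(a,b)\,\mathcal I_{a,b}J^N_{n+a+b}=R_n^N.\tag{11}$$

*Proof.* By continuity it suffices to consider a point with distinct coordinates. Put $\eta=1/(4N^2)$. Both sides are holomorphic on $\Omega\cap\{\operatorname{Re}\gamma>-\eta\}$, and each of the two convex components of this set meets $\operatorname{Re}\gamma<0$. So we may assume that $\gamma$ is non-real and $-\eta<\operatorname{Re}\gamma<0$.

We rescale by $1/N$. In this proof $x\in(N^{-1}I)^n$ denotes angles, and both sides of (11) are multiplied by $N^n$.

**Step 1: the window can be replaced by the whole circle.** For a finite set $\xi$ put

$$\Theta(x;\xi)=\sum_{\xi=y\sqcup z}W_n(|y|,|z|)\,q^{\sigma(y,x)+\sigma(x,z)+\sigma(y,z)}.$$

The left side of (11) is the integral of $\Theta(x;\xi)$ against the Janossy density of $x\cup\xi$, over all finite subsets $\xi$ of the window.

The identity $[u]q^v+[v]q^{-u}=[u+v]$ gives

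$$q^{n+b}\,W_n(a+1,b)+q^{-n-a}\,W_n(a,b+1)=W_n(a,b).$$

This says that $\Theta$ does not change when a point to the left of $x\cup\xi$ is added to $\xi$. Replacing $q$ by $q^{-1}$ gives the same statement for a point on the right. Thus $\Theta$ ignores all points outside the window, and the left side of (11) equals

$$\frac1{M!}\int_{\mathbb T^M}\Theta(x;\xi)\,\mathsf p_N(x,\xi)\,d\xi=\sum_{a+b=M}W_n(a,b)\,\mathcal I^{\mathbb T}_{a,b}\,\mathsf p_N(x).\tag{12}$$

Here $\mathcal I^{\mathbb T}_{a,b}$ is defined with $\mathbb T$ in place of $I$.

**Step 2: moving one particle.** For tuples $x$ in $\mathbb T$ and $v$ in $\mathbb R$ put

$$\Phi(x;v)=\prod_{i<j}\Big|2\sin\frac{x_i-x_j}2\Big|^{2\gamma}\prod_{j,l}\Big(2\cos\frac{x_j-\mathrm iv_l}2\Big)^{2\gamma}\prod_{l<m}\Big|2\sinh\frac{v_l-v_m}2\Big|^{2\gamma},$$

$$\Phi_{a,b}(x)=\frac1{a!\,b!}\int_{(0,\infty)^a\times(-\infty,0)^b}\Phi(x;v)\,dv.$$

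All powers are principal.

Every integral below involves at most $N$ particles, with at least one $x_j$ held fixed. These integrals converge absolutely. Indeed, the fixed point supplies the decay $\prod_le^{\operatorname{Re}\gamma\,|v_l|}$, which defines a finite measure. There are fewer than $N^2$ singular factors. Each is bounded by $C\max(1,|s|^{-2\eta})$, where $s$ is a difference of two coordinates (modulo $2\pi$ for angles) or a single $v_l$. Each such factor lies in $L^{N^2}$, so Hölder's inequality applies.

Let $x$ have $k\ge1$ entries. The function

$$G(y)=\Phi(x;v)\prod_j\Big(-2\mathrm i\sin\frac{y-x_j}2\Big)^{2\gamma}\prod_l\Big(2\cos\frac{y-\mathrm iv_l}2\Big)^{2\gamma}$$

is holomorphic in the half-strip $|\operatorname{Re}y|<\pi$, $\operatorname{Im}y>0$. It decays exponentially at infinity and has integrable power singularities on the boundary. Its boundary values are

$$G(y)=q^{\sigma(y,x)}\Phi(x,y;v)\quad(y\in\mathbb T),\qquad G(\pm\pi+\mathrm iu)=q^{\mp(k+\sigma(v,u))}\Phi(x;v,u)\quad(u>0).$$

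Put $s_k=\mathrm i(q^k-q^{-k})=-2\sin\pi\gamma k$. Cauchy's theorem gives

$$\int_{\mathbb T}q^{\sigma(y,x)}\Phi(x,y;v)\,dy=\int_0^\infty s_{k+\sigma(v,u)}\,\Phi(x;v,u)\,du .$$

Integrate over $v$ with $a$ positive and $b$ negative entries, and symmetrize in the $a+1$ positive variables. Since $\sum_{r=0}^as_{k+b+a-2r}=[a+1]s_{k+b}$, we obtain the first of the following identities between functions of $k$ variables:

$$\mathcal I^{\mathbb T}_{1,0}\Phi_{a,b}=[a+1]\,s_{k+b}\,\Phi_{a+1,b},\qquad\mathcal I^{\mathbb T}_{0,1}\Phi_{a,b}=[b+1]\,s_{k+a}\,\Phi_{a,b+1}.\tag{13}$$

The second follows from the symmetry $\Phi(-x;-v)=\Phi(x;v)$.

**Step 3: moving all $M$ particles.** Let $x$ have $n$ entries and let $a+b=M$. By (10) and (13),

$$\mathcal I^{\mathbb T}_{a,b}\Phi_{0,0}=\frac{(\mathcal I^{\mathbb T}_{0,1})^b(\mathcal I^{\mathbb T}_{1,0})^a}{[a]!\,[b]!}\Phi_{0,0}=\prod_{k=n+b}^{N-1}s_k\prod_{k=n+a}^{N-1}s_k\;\Phi_{a,b}.$$

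After multiplication by $W_n(a,b)$, the constant becomes

$$\Lambda=\prod_{k=n}^{N-1}s_k^2\Big/\prod_{k=2n}^{N+n-1}s_k,$$

which does not depend on $(a,b)$. The half-lines therefore join up, and (12) equals

$$\frac{N!\,g_1^N}{(2\pi)^Ng_N}\,\frac{\Lambda}{M!}\int_{\mathbb R^M}\Phi(x;v)\,dv.\tag{14}$$

Substitute $u_l=e^{v_l}/(1+e^{v_l})$ and $w_j=1-e^{\mathrm ix_j}$. Then $dv_l=du_l/(u_l(1-u_l))$, and

$$2\cos\frac{x_j-\mathrm iv_l}2=\frac{e^{-\mathrm ix_j/2}(1-w_ju_l)}{\sqrt{u_l(1-u_l)}},\qquad2\sinh\frac{v_l-v_m}2=\frac{u_l-u_m}{\sqrt{u_l(1-u_l)u_m(1-u_m)}}.$$

The resulting weight in $u$ is exactly $\varrho$. By (8), the integral in (14) equals

$$\prod_{i<j}\Big|2\sin\frac{x_i-x_j}2\Big|^{2\gamma}\,e^{-\mathrm i\gamma M\sum x_j}\,\Big(\int\varrho\Big)\sum_\kappa\tau^N_\kappa(w).$$

The reflection formula gives $s_k\Gamma(-\gamma k)=2\pi/g_k$. So, by (7), the total constant in (14) is

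$$\frac{N!}{M!}\Big(\frac{g_1}{2\pi}\Big)^n\frac{\prod_{k=2n}^{N+n-1}g_k\,\prod_{k=1}^Mg_k}{g_N\prod_{k=n}^{N-1}g_k^2}=\frac{N!}{M!}\Big(\frac{g_1}{2\pi}\Big)^n\prod_{k=0}^{n-1}\frac{g_k}{g_{n+k}}\prod_{k=1}^{n-1}\frac{g_{N+k}}{g_{N-k}}.$$

This is $N^{\Delta_n}A_n^N$. The computation also covers $M=0$, where $\sum_\kappa\tau_\kappa^N=1$. Undoing the scaling proves (11). ∎

## 5. Inversion

For a symmetric function $f$ on $I^n$, let $\mathcal M_nf$ be the sequence whose $k$-th entry is

$$(-1)^{n-k}\sum_{a+b=n-k}W_{1-n}(a,b)\,\mathcal I_{a,b}f$$

for $1\le k\le n$, and zero for $k>n$. Thus $T_{n,d}=\mathcal M_nR_{n,d}$.

**Proposition 6.** *Under the assumptions of Proposition 5, $J^N=\sum_{n=1}^N\mathcal M_nR_n^N$.*

*Proof.* The system (11) is unitriangular, so it suffices to check that the proposed sequence solves it. Substitute it into the $k$-th equation and use (10). We must show that the coefficient of $\mathcal I_{A,B}R^N_n$ vanishes whenever $m=A+B\ge1$, where $n=k+m$. Up to the factor $[A]![B]!$, this coefficient is

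$$\sum_{a=0}^A\sum_{b=0}^B\frac{(-1)^{m-a-b}\,W_k(a,b)\,W_{1-n}(A-a,B-b)}{[a]!\,[A-a]!\,[b]!\,[B-b]!}.\tag{15}$$

Write both $W$'s in terms of factorials. Up to a factor independent of $(a,b)$, their product is

$$\frac{[2k+a+b]_{m-1}}{[k+a]_B\,[k+b]_A}.$$

Introduce the sets

$$X_+=\{0,\dots,A\},\quad X_-=\{-k-i:0\le i<B\},$$

$$Y_+=\{0,\dots,B\},\quad Y_-=\{-k-i:0\le i<A\}.$$

Both $X=X_+\cup X_-$ and $Y=Y_+\cup Y_-$ have $m+1$ elements. The sum (15) is a multiple of $\sum_{X_+\times Y_+}\phi$, where

$$\phi(a,b)=\frac{[2k+a+b]_{m-1}}{\prod_{r\in X\setminus\{a\}}[a-r]\;\prod_{r\in Y\setminus\{b\}}[b-r]}.$$

For fixed $b$ we can write

$$\phi(a,b)=\frac{f(q^{2a})}{\prod_{r\in X\setminus\{a\}}(q^{2a}-q^{2r})}$$

with a polynomial $f$ of degree at most $m-1$. Thus $\sum_{a\in X}\phi(a,b)$ is an $m$-th divided difference of $f$, and it vanishes. Likewise $\sum_{b\in Y}\phi(a,b)=0$. It follows that

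$$\sum_{X_+\times Y_+}\phi=\sum_{X_-\times Y_-}\phi.$$

On $X_-\times Y_-$ we have $-(m-2)\le2k+a+b\le0$. So the numerator of $\phi$ contains the factor $[0]=0$. ∎

## 6. Proofs of Theorems 1 and 2

### The limit $N\to\infty$

Let $\gamma$ range in a compact subset of $\operatorname{Re}\gamma>0$. Stirling's formula gives $\log g_k=\gamma k\log k+O(k)$, and hence $|A_n|\le C^{n^2}n^{-cn^2}$. For $k<N$, the digamma asymptotics give

$$\log\frac{g_{N+k}}{g_{N-k}}=\gamma\int_{N-k}^{N+k}\big(\log s+O(1)\big)\,ds.$$

The real part is at most $2k\operatorname{Re}\gamma\,\log N+Ck$. Consequently, uniformly in $N\ge n$, the factor multiplying $\sum_\kappa\tau^N_\kappa$ in $R_n^N$ is bounded by $C^{n^2}n^{-cn^2}$.

For $a+b<n$, the number $W_{1-n}(a,b)$ is a ratio of two products of $a+b$ sines. Up to sign, those in the denominator are $\sin\pi k\gamma$ for distinct $k\in[n,2n-2]$. Also $\mathcal I_{a,b}$ has norm at most $C^{n^2}$ on functions of $n$ variables. Hence

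$$\|\mathcal M_nf\|\le C^{n^2}\omega_{2n-1}^{-1}\sup|f|.$$

By Lemma 4, the contribution of all partitions of size $d$ to $\mathcal M_nR^N_n$ therefore has norm at most

$$\frac{C^{n^2+d}\,n^{-cn^2}}{\omega_{2n+d}}\prod_{s=1}^d\Big(\frac1{\sqrt s}+\frac1N\Big).\tag{16}$$

As $N\to\infty$ with $n$ and $\kappa$ fixed, we have $A_n^N\to A_n$, $Nw_j\to-\mathrm ix_j$ and $N^{-d}(M\gamma)_\kappa\to\gamma^d$. Each term of $R^N_n$ thus converges uniformly to the corresponding term of $R_n$. By (9), (16), Proposition 6 and dominated convergence,

$$J^N\longrightarrow\sum_{n\ge1}\mathcal M_nR_n\quad\text{in }\mathcal X,\tag{17}$$

uniformly on $\Omega\cap\{\operatorname{Re}\gamma\ge c\}$ for every sector $\Omega$ and every $c>0$.

### Proof of Theorem 1

Each $J^N$ is a holomorphic $\mathcal X$-valued function on $\operatorname{Re}\gamma>0$, by its definition. Take a rectangle $[\gamma_1,\gamma_2]+\mathrm i[-L,L]$ with $\gamma_1,\gamma_2\in\mathcal D$. Apart from the two points $\gamma_1,\gamma_2$, its boundary lies in the union of two sectors. By (17) and continuity, $(J^N)$ is uniformly Cauchy on the boundary. By the maximum principle it is uniformly Cauchy inside.

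Such rectangles exhaust the half-plane. So $J^N$ converges locally uniformly on $\operatorname{Re}\gamma>0$ to a holomorphic function $J$.

For real $\gamma$, formula (1) shows that convergence in $\mathcal X$ implies convergence in total variation of the configuration in $I$. The weak limit of $\{N\theta_j\}$ is $\mathrm{Sine}_\beta$ [KS, Na], which almost surely has no point at $0$ or $t$. Hence $J$ is its sequence of Janossy densities.

Finally, (1) is a continuous affine functional on $\mathcal X$ when $f$ grows at most exponentially. The correlation functions

$$\rho_k(x)=\sum_{m\ge0}\frac1{m!}\int_{I^m}J_{k+m}(x,y)\,dy$$

are continuous linear functionals. By translation invariance, this covers every bounded window. ∎

### Proof of Theorem 2

Let $N\to\infty$ in (16), and expand the exponential in $F_n$. Its part of degree $r$ is at most $(Cn)^r/r!$. Using $r!\,(d-r)!\ge2^{-d}d!$ and $\sum_r(Cn)^r/\sqrt{r!}\le e^{C'n^2}$, we get

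$$\|T_{n,d}\|\le\frac{C^{n^2+d}\,n^{-cn^2}}{\omega_{2n+d}\sqrt{d!}},\qquad\text{and hence}\qquad\sum_{2n+d=m}\|T_{n,d}\|\le\frac{C^m}{\omega_m\sqrt{m!}}.\tag{18}$$

Together with (17), this proves the theorem for non-real $\gamma$.

To reach the real axis, put

$$S_m=\sum_{2n+d\le m}T_{n,d},\qquad\Pi_m=\prod_{k=1}^m\sin\pi k\gamma.$$

Each $T_{n,d}$ is meromorphic by its definition. By (18), $\Pi_mS_m$ is locally bounded, and therefore holomorphic.

Fix $\gamma_1<\gamma_2$ in $\mathcal D$, and consider the thin rectangle $[\gamma_1,\gamma_2]+\mathrm i[-1/m,1/m]$. Let $m'>m$.

* On the vertical sides, $\omega_{m'}\ge c^{m'}$.
* On the horizontal sides, $\delta_k\ge\min(1,k/m)$, so $\omega_{m'}\ge m!/m^m\ge e^{-m}$.

Summing (18) over $m'>m$ gives $\|J-S_m\|\le C^m/\sqrt{m!}$ on the boundary. At its two real points this follows by continuity. Throughout the rectangle we have $\omega_m\le|\Pi_m|\le C^m$. The maximum principle, applied to $\Pi_m(J-S_m)$, yields

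$$\|J-S_m\|\le\frac{C^m}{\omega_m\sqrt{m!}}\qquad\text{for }\gamma_1\le\operatorname{Re}\gamma\le\gamma_2,\ \ |\operatorname{Im}\gamma|\le\frac1m.\tag{19}$$

*Case 1.* For $\gamma\in\mathcal D$, insert $\omega_m\ge c^m$ into (18) and (19).

*Case 2.* Let $\gamma_0=p/r\in(\gamma_1,\gamma_2)$, and let $m$ be large. On the circle $|\gamma-\gamma_0|=1/(2rm)$ we have $\delta_k\ge k/(2rm)$ for $k\le m$. So $\omega_m\ge(2re)^{-m}$ there. The only possible zero of $\Pi_m$ inside this circle is $\gamma_0$. Hence, for $2n+d\le m$, the average of $T_{n,d}$ over the circle is its constant Laurent term. Averaging (18) gives absolute convergence. Averaging (19) identifies the sum as $J(\gamma_0)$.

*Case 3.* For $k<r$ we have $\delta_k(\gamma)\ge\delta_k(p/r)/2$. Since $\prod_{k=1}^{r-1}|2\sin(\pi kp/r)|=r$, it follows that $\omega_{r-1}\ge(4\pi)^{-(r-1)}$. Apply (19) with $m=r-1$. ∎

## 7. Proof of Theorem 3

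For a symmetric polynomial $f$ in $n$ variables put

$$\ell(f)=\int_{[0,1]^n}fV^{2\gamma}\Big/\int_{[0,1]^n}V^{2\gamma}.$$

Selberg's formula gives $\frac{A_n}{n!}\int_{[0,1]^n}V^{2\gamma}=K_n$. For $n=k+a+b$, the symmetrization used in (10) gives

$$\frac1{k!}\int_{I^k}\mathcal I_{a,b}f=\frac{[n]!}{[a]![b]![k]!}\cdot\frac1{n!}\int_{I^n}f.$$

Now $\mathbb P(\mathcal N_t=k)=\frac1{k!}\int_{I^k}J_k$ for $k\ge1$, and the case $k=0$ follows by complementation. Integrating Theorem 2 therefore proves (3), provided that

$$\ell\big(F_n(tx)\big)=B_n(t)\tag{20}$$

as power series in $t$ with coefficients rational in $\gamma$.

For termwise differentiation, bound the coefficient of $t^{\Delta_n+d}$ by (18) at $t=1$. On compact subsets of $\operatorname{Re}t>0$ we have $|t^{\Delta_n+d}|\le C^{n^2+d}$. So in cases 1 and 2 the series converges locally uniformly in this half-plane, and may be differentiated.

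It remains to prove (20). For $n=1$, formula (6) gives

$$F_1(x)=e^{-\mathrm i\gamma x}\sum_\kappa\frac{(-\mathrm i\gamma)^{|\kappa|}P_\kappa[-x]}{h'_\kappa}=1.$$

For $n\ge2$ we identify a double Selberg average with a conformal block. This identification is familiar in physics [DF, IO], and we prove the case we need.

### The cited results

Consider the Virasoro Verma module of central charge $1-6\varepsilon^2/\gamma$ and highest weight

$$\mathsf d(\alpha)=(\alpha^2-\varepsilon^2/4)/\gamma.$$

By Kac's determinant formula [KR], it is irreducible unless $2\alpha=\pm(s-r\gamma)$ for some integers $r,s\ge1$.

Assume it is irreducible, with highest vector $\mathbf 1$. Given weights $\mathsf d_0,\mathsf d_z,\mathsf d_1,\mathsf d_\infty$, there are a unique functional $\mathcal L$ and a unique graded series $\Psi=\sum_d\Psi_d$ such that $\mathcal L(\mathbf 1)=1$, $\Psi_0=\mathbf 1$ and

$$\mathcal L\circ L_{-k}=\mathcal L\circ(L_0+k\mathsf d_z-\mathsf d_0),\qquad L_k\Psi=(L_0+k\mathsf d_1-\mathsf d_\infty)\Psi\qquad(k\ge1).\tag{21}$$

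The four-point conformal block is the formal series $\sum_d\mathcal L(\Psi_d)z^d$.

Take $\mathsf d_z=0$, $\mathsf d_0=\mathsf d(\alpha_0)$ and $\mathsf d_1=\mathsf d_\infty=\mathsf d(\alpha_1)$. The Alday–Gaiotto–Tachikawa formula, proved in [AFLT], then states that

$$\sum_d\mathcal L(\Psi_d)z^d=\sum_{\lambda,\mu}z^{|\lambda|+|\mu|}\frac{U_\lambda(\alpha)\,U_\mu(-\alpha)}{D_{\lambda\mu}(2\alpha)},\tag{22}$$

where

$$U_\lambda(\alpha)=(\alpha-\alpha_0)_\lambda\,(\alpha+\alpha_0)_\lambda\,(\alpha+\tfrac\varepsilon2)_\lambda\,(\alpha+\tfrac\varepsilon2+2\alpha_1)_\lambda .$$

This is an identity of rational functions at each order in $z$. In the notation of [AFLT], $b^2=-\gamma$, and our momenta are theirs multiplied by $b$. Their $U(1)$ factor equals $1$ because we take their $\alpha_2=0$.

### Verification of (21)

Fix $N>n$ and an irrational $\gamma\in(-1/N,0)$. On $\mathbb C[p_1,p_2,\dots]$ write $\partial_k=k\,\partial/\partial p_k$, and for $k\ge1$ put

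$$L_{-k}=\sum_{m\ge1}p_{m+k}\partial_m+\gamma\sum_{r=1}^{k-1}p_rp_{k-r}+\big(2n\gamma+\varepsilon(1+k)\big)p_k,$$

$$L_k=\sum_{m\ge1}p_m\partial_{m+k}+\frac1{4\gamma}\sum_{r=1}^{k-1}\partial_r\partial_{k-r}+\frac{2n\gamma+\varepsilon(1-k)}{2\gamma}\partial_k,$$

$$L_0=\Delta_n+\sum_{m\ge1}p_m\partial_m.$$

This is the standard oscillator representation [KR], with the central charge above and $2\alpha=2n\gamma+\varepsilon=1+(2n-1)\gamma$. The corresponding Verma module is irreducible. It has the same graded dimensions as this representation, so the two are isomorphic.

Let $\zeta(u)=u^{k+1}-u$. The flow of $\zeta$ preserves $[0,1]$, and it multiplies $u$, $1-u$ and $u-u'$ by smooth positive factors. Differentiating the change-of-variables formula therefore gives

$$\int\sum_l\frac{\partial}{\partial u_l}\big(\zeta(u_l)\,f\,\mathsf w\big)\,du=0\tag{23}$$

for every polynomial $f$ and for each of the integrable weights $\mathsf w=V^{2\gamma}$ and $\mathsf w=\varrho$.

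For symmetric $f$ in $n$ variables and $k\ge0$, direct differentiation gives

$$\sum_j\frac\partial{\partial x_j}\big(x_j^{k+1}fV^{2\gamma}\big)=V^{2\gamma}L_{-k}f.$$

So (23) says that $\ell\circ L_{-k}=\ell\circ L_0$. This is the first relation in (21), with $\mathcal L=\ell$ and $\mathsf d_0=\mathsf d_z=0$.

Next put $\pi_k=\sum_{l=1}^Mu_l^k$ and

$$\mathcal K=\exp\Big(-\sum_{k\ge1}\frac{p_k}k(\nu+2\gamma\pi_k)\Big),\qquad\Psi=\langle\mathcal K\rangle_\varrho,\qquad\mathsf d_1=\mathsf d(\gamma N/2)=\frac{\nu(\nu+2\varepsilon)}{4\gamma}.$$

Using $\nu=-\gamma N-\varepsilon$ and $N=n+M$, one finds that the two expressions

$$\frac{\big(L_k-L_0-(k-1)\mathsf d_1\big)\mathcal K}{\mathcal K}\qquad\text{and}\qquad\frac1{\mathcal K\varrho}\sum_l\frac\partial{\partial u_l}\big(\zeta(u_l)\mathcal K\varrho\big)$$

are both equal to

$$-2\gamma\sum_{m\ge1}p_m(\pi_{m+k}-\pi_m)+\sum_{r=1}^{k-1}(\gamma\pi_r\pi_{k-r}+\nu\pi_r)+\big(\varepsilon(k-1)-2n\gamma\big)\pi_k+\gamma nM.$$

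By (23), $\Psi$ satisfies the second relation in (21) with $\mathsf d_\infty=\mathsf d_1$. In view of (8), the conformal block is

$$\sum_d\ell(\Psi_d)z^d=\ell\Big(\prod_j(1-zx_j)^\nu\sum_\kappa\tau_\kappa^N(zx)\Big).\tag{24}$$

### Conclusion

In (22) take $\alpha_1=\gamma N/2$ and $\alpha=\alpha_0+n\gamma$, with $\alpha_0$ generic. The factor $(\alpha-\alpha_0)_\lambda=(n\gamma)_\lambda$ removes every $\lambda$ with more than $n$ rows.

Now let $\alpha_0\to\varepsilon/2$. The conformal block is continuous there, because the Verma module is irreducible. No remaining denominator vanishes. Indeed, each factor has the form $A+B\gamma$ with integers $A,B$, and:

* in $E_{\lambda\lambda}(0)$ and $E_{\mu\mu}(0)$ we have $A+B\ge1$;
* in $E_{\lambda\mu}(2\alpha)$ we have $A\ge1$;
* in $E_{\mu\lambda}(-2\alpha)$ we have $B\le1-n<0$.

So (24) equals the series defining $B_n$, with $(-\mathrm i\gamma t)^{|\lambda|+|\mu|}$ replaced by

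$$z^{|\lambda|+|\mu|}\,(\gamma N+n\gamma+\varepsilon)_\lambda\,(\gamma N-n\gamma)_\mu .$$

At each order in $z$, both sides are rational in $\gamma$; for $\ell$ this follows from Kadell's integral. The identity therefore holds for all $\gamma\notin\mathbb Q$ and all $N>n$. Put $z=-\mathrm it/N$ and let $N\to\infty$ coefficient by coefficient. One side tends to $\ell(F_n(tx))$ and the other to $B_n(t)$. This proves (20) and Theorem 3. ∎

## 8. Comparison with known cases

By (21), each coefficient of the block (24) is a polynomial in $\mathsf d_1$, hence an even polynomial in $N$. Therefore $B_n$ is even in $t$. Write $t=2\pi s$.

**$\beta=1$.** Here $K_2=1/(288\pi)$, $K_3=1/(518400\pi^2)$ and $B_2=1-3t^2/400+\cdots$. Formula (4) gives

$$1-s+\frac{\pi^2s^3}{36}-\frac{\pi^4s^5}{1200}+\frac{\pi^4s^6}{8100}+\cdots.$$

**$\beta=2$.** Here $K_2=1/(576\pi^2)$ and $B_2=1-t^2/75+\cdots$. Formula (4) gives

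$$1-s+\frac{\pi^2s^4}{36}-\frac{\pi^4s^6}{675}+\cdots.$$

These are the classical expansions for the orthogonal and unitary ensembles [Me].

**General $\beta$.** The pair correlation is $\partial_t^2\,\mathbb E\binom{\mathcal N_t}2$. By (3), its $n=3$ term has order $t^{1+3\beta}$ and weight $v_{3,2}+3v_{3,3}=1-\sec\pi\beta$. This agrees with the exponent and the trigonometric factor of the correction found by Fang [Fa] for $\beta<1/2$.

## References

[AFLT] V. Alba, V. Fateev, A. Litvinov, G. Tarnopolskiy, On combinatorial expansion of the conformal blocks arising from AGT conjecture, *Lett. Math. Phys.* 98 (2011); arXiv:1012.1312.

[AN] T. Assiotis, J. Najnudel, Moments of CβE field partition function, Sine$_\beta$ correlations and stochastic zeta, arXiv:2602.08739.

[As] T. Assiotis, BKT transition for Sine$_\beta$, arXiv:2610.13484.

[DF] V. Dotsenko, V. Fateev, Four-point correlation functions and the operator algebra in 2D conformal invariant theories with central charge $C\le1$, *Nucl. Phys. B* 251 (1985).

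[Fa] W. Fang, Critical and subcritical fusion asymptotics for Sine$_\beta$ correlation functions, arXiv:2609.07239; see also arXiv:2608.23742 and arXiv:2609.11543.

[Fo] P. Forrester, *Log-Gases and Random Matrices*, Princeton, 2010.

[FW] P. Forrester, S. O. Warnaar, The importance of the Selberg integral, *Bull. Amer. Math. Soc.* 45 (2008).

[GIL] O. Gamayun, N. Iorgov, O. Lisovyy, How instanton combinatorics solves Painlevé VI, V and III's, *J. Phys. A* 46 (2013); arXiv:1302.1832.

[Ha] Z. N. C. Ha, Fractional statistics in one dimension: view from an exactly solvable model, *Nucl. Phys. B* 435 (1995).

[HL] G. H. Hardy, J. E. Littlewood, Notes on the theory of series (XXIV): a curious power-series, *Proc. Cambridge Philos. Soc.* 42 (1946).

[IO] H. Itoyama, T. Oota, Method of generating $q$-expansion coefficients for conformal block and $\mathcal N=2$ Nekrasov function by β-deformed matrix model, *Nucl. Phys. B* 838 (2010).

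[Kad] K. Kadell, The Selberg–Jack symmetric functions, *Adv. Math.* 130 (1997).

[Kan] J. Kaneko, Selberg integrals and hypergeometric functions associated with Jack polynomials, *SIAM J. Math. Anal.* 24 (1993).

[KnS] F. Knop, S. Sahi, A recursion and a combinatorial formula for Jack polynomials, *Invent. Math.* 128 (1997).

[KR] V. Kac, A. Raina, *Bombay Lectures on Highest Weight Representations of Infinite Dimensional Lie Algebras*, World Scientific, 1987.

[KS] R. Killip, M. Stoiciu, Eigenvalue statistics for CMV matrices: from Poisson to clock via random matrix ensembles, *Duke Math. J.* 146 (2009).

[LQVV] Y. Li, Y. Qu, B. Valkó, B. Virág, Analyticity of Sine$_\beta$ pair correlations, arXiv:2611.26344.

[Ma] I. G. Macdonald, *Symmetric Functions and Hall Polynomials*, 2nd ed., Oxford, 1995.

[Me] M. L. Mehta, *Random Matrices*, 3rd ed., Elsevier, 2004.

[Na] F. Nakano, Level statistics for one-dimensional Schrödinger operators and Gaussian beta ensemble, *J. Stat. Phys.* 156 (2014).

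[Ok] A. Okounkov, On $n$-point correlations in the log-gas at rational temperature, arXiv:hep-th/9702001.

[QV] Y. Qu, B. Valkó, On the pair correlation function of the Sine$_\beta$ process, arXiv:2509.15446.

[VV] B. Valkó, B. Virág, Continuum limits of random matrices and the Brownian carousel, *Invent. Math.* 177 (2009); arXiv:0712.2000.
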